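\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\def\R{\mathbb R}
\def\d{\partial}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\cU{\mathcal U}
\renewcommand\div{{\rm div}\,}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Inhomogeneous Navier-Stokes equations in rough domains]
{Uniqueness of 2D inhomogeneous viscous flows in rough domains
via a boundary Harnack principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional inhomogeneous incompressible Navier-Stokes equations
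with no-slip condition in an open set that is only flat in the sense of Reifenberg.
The set may be unbounded and its boundary may be fractal. For any density bounded
and bounded away from zero and any velocity in $L^2,$ we prove that there is exactly
one weak solution in the energy space.

Earlier uniqueness proofs require a Lipschitz velocity at positive times, which
cannot be expected here. We show instead that, near the wall, the velocity is a
multiple of one steady vector field, up to a smoother remainder. As a result, the
gradient of the flow grows at most like a small negative power of the distance to
the boundary, a loss that is absorbed by Hardy's inequality.
\end{abstract}
\keywords{Inhomogeneous Navier-Stokes equations, uniqueness, rough density,
Reifenberg flat domains, boundary Harnack principle}
\subjclass[2010]{35Q30, 76D03, 76D05}
\maketitle

\section*{Introduction}

The theorem of O.A. Ladyzhenskaya \cite{Lady} and of J.-L. Lions and G. Prodi \cite{LP}
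states that the two-dimensional Navier-Stokes equations have a unique solution in the
energy space. Its proof uses nothing but the inequality
\begin{equation}\label{eq:lad}
\|z\|_{L^4}^2\leq C\|z\|_{L^2}\|\nabla z\|_{L^2},\qquad z\in H^1_0(\Omega),
\end{equation}
so that the regularity of the fluid domain $\Omega$ is irrelevant.
\medbreak
If the density $\rho$ of the fluid is variable, then the velocity $u$ and the
pressure $P$ obey
$$
\left\{\begin{aligned}
&\rho_t+\div(\rho u)=0&&\hbox{in }\ \R_+\times\Omega,\\
&(\rho u)_t+\div(\rho u\otimes u)-\Delta u+\nabla P=0&&\hbox{in }\ \R_+\times\Omega,\\
&\div u=0&&\hbox{in }\ \R_+\times\Omega,\\
&u|_{\d\Omega}=0,\qquad(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{aligned}\right.\leqno(INS)
$$
The viscosity has been set to $1$ by rescaling. We shall assume that
\begin{equation}\label{eq:rho0}
0<\rho_*\leq\rho_0\leq\rho^*<\infty.
\end{equation}
The formal energy balance is
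\begin{equation}\label{eq:energy}
\|(\sqrt\rho\,u)(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\,d\tau
=\|\sqrt{\rho_0}\,u_0\|_{L^2}^2,
\end{equation}
and it leads to global weak solutions \cite{K,Simon,PLL}. Uniqueness is much harder
than for constant density, because one has to compare two discontinuous functions
that are carried by two different flows.

Strong solutions were shown to be unique by O.A. Ladyzhenskaya and V.A. Solonnikov
\cite{LS}, and merely bounded densities were reached in \cite{PZZ,DM} for subcritical
velocities. R.~Danchin \cite{D} obtained uniqueness for all large data in a critical
subspace of $L^2,$ in the plane, the torus or a bounded $C^2$ domain, by proving that
\begin{equation}\label{eq:Lip}
\nabla u\in L^1(0,T;L^\infty).
\end{equation}
T. Hao, F. Shao, D. Wei and Z. Zhang \cite{HSWZ} then covered all $L^2$ velocities in
the plane. They discovered that \eqref{eq:Lip} may be relaxed to
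\begin{equation}\label{eq:Lip2}
\sqrt t\,\nabla u\in L^2(0,T;L^\infty).
\end{equation}
The class of all solutions satisfying the energy inequality is studied in
\cite{CDSV,S}, and recent results with vacuum are given in \cite{V,W}.
\medbreak
Thus the conditions on the data have reached the level of the classical theorem, but
those on the domain have not. To the best of our knowledge, all published proofs go
through \eqref{eq:Lip} or \eqref{eq:Lip2}, and these properties are lost as soon as
the wall is rough. At a corner of opening larger than $\pi,$ however slightly,
solutions of the Stokes system behave in general like $|x|^\lambda$ with $\lambda<1$
(see \cite{Dauge}). This singularity is stationary, so that parabolic smoothing and
time weights are of no help. If $d$ is the distance to the boundary, one can only hope
for $|\nabla u|\lesssim d^{-\eps}.$ Gronwall's lemma then allows neighbouring particles
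to separate by a factor $\exp(d^{-\eps}),$ which is of no use.

Our goal is to prove uniqueness in the whole energy space in spite of this. The class
of domains includes all bounded $C^1$ domains, Lipschitz domains with small constant,
and domains with fractal boundary. The reason for uniqueness is that the unbounded part
of $\nabla u$ is a \emph{shear} along a fixed family of curves, which separates
particles only by a power of $d.$
\medbreak
The results are stated in Section \ref{s:results}. Section \ref{s:stokes} deals with
the Stokes system near a rough wall. In Section \ref{s:weak}, we construct weak
solutions and show that all of them satisfy time weighted estimates. The flow is
studied in Section \ref{s:flow}, and uniqueness is proved in Section \ref{s:uniq}.
Geometric facts are collected in the Appendix.
\medbreak\noindent{\bf Notation.}
We write $\|\cdot\|$ for the $L^2(\Omega)$ norm, $\|\cdot\|_p$ for the $L^p(\Omega)$
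norm, and $Dv$ for the Jacobian matrix of $v.$ We set $\nabla^\perp:=(-\d_2,\d_1),$
$$d(x):={\rm dist}(x,\R^2\setminus\Omega)\andf\omega_\ell:=\min(1,d/\ell).$$
The spaces $H$ and $V$ are the closures in $L^2$ and $H^1$ of the smooth divergence
free fields with compact support in $\Omega.$ Their elements are extended by zero.
The Stokes operator $A$ is the self-adjoint operator on $H$ associated with the form
$\int\nabla u:\nabla v$ on $V.$ Finally, $\dot u:=u_t+u\cdot\nabla u,$ and
$a\simeq b$ means $C^{-1}b\leq a\leq Cb.$

\section{Results and strategy}\label{s:results}

The following notion goes back to E.R. Reifenberg \cite{R}.
\begin{definition}
A nonempty open set $\Omega\subset\R^2$ is \emph{$(\delta,r_0)$-flat} if for all
$z\in\d\Omega$ and $r\in(0,r_0]$ there is a unit vector $n=n(z,r)$ such that
$$\{x\in B_r(z):\ (x-z)\cdot n>\delta r\}\subset\Omega\cap B_r(z)
\subset\{x:\ (x-z)\cdot n>-\delta r\}.$$
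\end{definition}
Since $n$ may rotate as $r$ decreases, the boundary need not be a graph, nor have
locally finite length. Von Koch snowflakes with a small angle are examples.
A bounded $C^1$ domain is $(\delta,r_0)$-flat for every $\delta>0,$ with $r_0$
depending on $\delta.$

\begin{definition}
Let $E_T:=L^\infty(0,T;H)\cap L^2(0,T;V).$ A \emph{weak solution} of (INS) is a pair
$(\rho,u)$ with $\rho$ bounded and $u\in E_T$ for all $T>0,$ such that the mass
equation holds with datum $\rho_0$ in the sense of distributions, and
$$\int_0^\infty\!\!\!\int_\Omega\bigl(\rho u\cdot(\varphi_t+u\cdot\nabla\varphi)
-\nabla u:\nabla\varphi\bigr)dx\,dt+\int_\Omega\rho_0u_0\cdot\varphi(0)\,dx=0$$
for all divergence free $\varphi\in C_c^\infty([0,\infty)\times\Omega).$
\end{definition}
No energy inequality is required. Here is our main result.

\begin{theorem}\label{thm:1}
There is an absolute constant $\delta_0>0$ with the following property. Let $\Omega$
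be $(\delta_0,r_0)$-flat for some $r_0>0,$ let $\rho_0$ satisfy \eqref{eq:rho0} and let
$u_0\in H.$ Then (INS) has exactly one weak solution. It satisfies $u\in C(\R_+;H),$
the energy balance \eqref{eq:energy} and, for all $T>0,$
\begin{equation}\label{eq:decay}
\sup_{0<t\leq T}\bigl(\sqrt t\,\|\nabla u\|+\sqrt t\,\|u\|_\infty+t\|\dot u\|\bigr)
+\int_0^T\bigl(t\|\dot u\|^2+t^2\|\nabla\dot u\|^2\bigr)dt<\infty.
\end{equation}
Furthermore, there are $T_0>0$ and $C,$ depending on $(\rho,u),$ such that any weak
solution $(\wt\rho,\wt u)$ with data $(\rho_0,\wt u_0)$ satisfies
\begin{equation}\label{eq:stab}
\|\wt u-u\|_{L^\infty(0,T_0;L^2)}+\|\nabla(\wt u-u)\|_{L^2(0,T_0;L^2)}
\leq C\|\wt u_0-u_0\|.
\end{equation}
\end{theorem}

The constant $\delta_0$ depends neither on the size of the data nor on
$\rho^*/\rho_*.$ The substitute for \eqref{eq:Lip} concerns the flow $X(t;s,\cdot)$
of $u$ from time $s$ to time $t.$

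\begin{theorem}\label{thm:2}
For every $\gamma\in(0,1/5]$ there is $\delta_\gamma>0$ with the following property.
Let $\Omega$ be $(\delta_\gamma,r_0)$-flat and let $(\rho,u)$ be a weak solution with
data as above. Then there are $T_0>0$ and $C$ such that, for $0<s\leq t\leq T_0,$ the
map $X(t;s,\cdot)$ is a measure preserving $C^1$ diffeomorphism of $\Omega,$ and
\begin{equation}\label{eq:DX}
|DX(t;s,x)|\leq C\biggl(\frac{\sqrt t}{\min(\sqrt s,d(x))}\biggr)^{\gamma}
\quad\hbox{for all }\ x\in\Omega.
\end{equation}
Moreover, uniformly in $s$ and $t,$ we have for $|x-y|\leq1/C,$
\begin{equation}\label{eq:holder}
|X(t;s,x)-X(t;s,y)|\leq C|x-y|^{1-\gamma}.
\end{equation}
\end{theorem}

\begin{remark}
Theorem \ref{thm:1} covers the plane and the bounded $C^2$ domains of \cite{D}.
In the plane, uniqueness among solutions with the energy inequality is due to
\cite{HSWZ,S}. The new feature is the roughness of the wall. We do not reach the full
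generality of the constant density theorem: vacuum and boundaries that are far from
flat are not treated.
\end{remark}

The proof has four steps.

First, we construct near each boundary point a Stokes flow $b=\nabla^\perp\Psi$ that
does not vanish inside $\Omega.$ We show that \emph{every} solution of the Stokes
system agrees near the wall with a multiple of $b,$ up to an error whose gradient is
$O(\sqrt d).$ We use the compactness method of M. Avellaneda and F.-H. Lin \cite{AL},
which was brought to Reifenberg domains in \cite{BW}. Approximating by multiples of a
reference solution is the approach of \cite{DS} to boundary Harnack inequalities.
Related large-scale expansions for the Stokes system can be found in \cite{HPZ}.

Second, we prove the time weighted estimates of \cite{PZZ,D} without $H^2$ regularity,
which fails in our setting. They apply to every weak solution, by a duality argument
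in the spirit of \cite{LM}.

The third step is the key one. The function $\Psi$ is an approximate first integral of
$u,$ and $b$ is an approximate solution of the linearized flow equation. In the frame
$(b,b^\perp/|b|^2),$ that equation is almost triangular. One off-diagonal entry is as
large as a small negative power of $d,$ but the other one is of order $\sqrt d.$ Their
product is small, whence \eqref{eq:DX}.

Last, we estimate the difference of two densities in $\dot W^{-1,4}$ by duality,
following the scheme of \cite{HSWZ}. The singular weight in \eqref{eq:DX} falls on the
difference of the velocities, which vanishes at the boundary.
\medbreak
From now on, we fix $\gamma\in(0,1/5]$ and set $\eps:=\gamma/22\leq1/100.$ The flatness
$\delta$ is taken small in terms of $\eps$ only, and $\delta_0:=\delta_{1/5}.$ By the
scaling invariance of (INS), we may assume that $r_0=10^3.$

\section{The Stokes system near a rough wall}\label{s:stokes}

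In this section, constants depend only on $\eps.$ For $z\in\d\Omega$ and $r\leq20,$
we say that $(\psi,f)$ is a \emph{solution in $B_r(z)$} if $\psi\in H^2(B_r(z))$
vanishes outside $\Omega,$ $f\in L^2,$ and
\begin{equation}\label{eq:bih}
\int\Delta\psi\,\Delta\phi\,dx=\int f\cdot\nabla^\perp\phi\,dx
\quad\hbox{for all }\ \phi\in C_c^\infty(\Omega\cap B_r(z)).
\end{equation}
The point $z$ being understood, we set
$$[\psi]_r:=r^{-2}\sup_{B_r(z)}|\psi|,\qquad F_r:=\|f\|_{L^2(\Omega\cap B_r(z))},
\qquad q_r(x):=\bigl((x-z)\cdot n(z,r)\bigr)_+^2.$$
Suppose that $v\in V$ and $f\in L^2$ satisfy the Stokes system, that is,
\begin{equation}\label{eq:stokes}
\int\nabla v:\nabla\varphi\,dx=\int f\cdot\varphi\,dx
\quad\hbox{for all }\ \varphi\in V.
\end{equation}
By Lemma \ref{l:geo}(iv), we have $v=\nabla^\perp\psi$ where $(\psi,f)$ is a solution
in $B_{20}(z).$ As $\psi$ vanishes on a fixed portion of $B_\ell(z),$ the Poincar\'e
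and Sobolev inequalities give
\begin{equation}\label{eq:start}
[\psi]_\ell\leq C\ell^{-1}\|\nabla v\|_{L^2(B_\ell(z))}.
\end{equation}
We shall use the classical interior estimates for \eqref{eq:bih}. If
$B_{2\varrho}(x)\subset\Omega,$ $W:=B_\varrho(x)$ and
$S:=\varrho^{-2}\sup_{B_{2\varrho}(x)}|\psi|,$ then
\begin{align}\label{eq:int1}
\varrho^{-1}\|\nabla\psi\|_{L^\infty(W)}+\varrho^{-\frac12}\|\nabla^2\psi\|_{L^4(W)}
+\|\nabla^3\psi\|_{L^2(W)}&\leq C\bigl(S+\|f\|_{L^2(B_{2\varrho}(x))}\bigr),\\
\label{eq:int2}
\|\nabla^2\psi\|_{L^\infty(W)}+\varrho^{\frac12}\|\nabla^2\psi\|_{\dot C^{1/2}(W)}
&\leq C\bigl(S+\varrho^{\frac12}\|f\|_4\bigr).
\end{align}
After subtracting a suitable affine function from $\psi,$ one may replace $S$ with
$\varrho^{-1}\|\nabla^2\psi\|_{L^2(B_{2\varrho}(x))}.$

\subsection{Passing from one scale to the next}

\begin{lemma}\label{l:step}
There is an absolute constant $C_0\geq1$ such that, for all $\theta\in(0,1/4]$ and
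$\eta>0,$ the following holds with some $C_1$ if $\delta$ is small enough. Let
$(\psi,f)$ be a solution in $B_r(z),$ let $a\in\R$ and $e:=[\psi-aq_r]_r.$ Then there
is $a'\in\R$ such that
$$|a'-a|\leq C_0e+\eta|a|+C_1F_r\andf
[\psi-a'q_{\theta r}]_{\theta r}\leq C_0\theta e+\eta|a|+C_1F_r.$$
\end{lemma}
\begin{proof}
We may assume that $z=0,$ $r=1$ and $n(0,1)=(0,1).$ Suppose that the statement fails
with $\delta=1/k$ and $C_1=k,$ for some $\Omega_k,$ $\psi_k,$ $f_k$ and $a_k.$
Normalize so that $|a_k|+e_k+k\|f_k\|_{L^2(B_1)}=1.$ Up to extraction, these three terms
converge to $|a|,$ $e$ and $F,$ with $a_k\to a.$

By Lemma \ref{l:geo}(ii), we may test \eqref{eq:bih} with $\chi^4\psi_k$ for any
$\chi\in C_c^\infty(B_1).$ Since $|\psi_k|\leq1,$ the resulting Caccioppoli inequality
bounds $\psi_k$ in $H^2_{loc}(B_1).$ Hence a subsequence converges locally uniformly to
some $\bar\psi.$ The function $h:=\bar\psi-a(x_2)_+^2$ belongs to $H^2_{loc}(B_1),$
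vanishes for $x_2\leq0,$ is biharmonic for $x_2>0,$ and satisfies $|h|\leq e.$
Boundary regularity for the Dirichlet problem on a half-disc \cite{ADN} gives, with an
absolute constant $C\geq1,$
$$|h(x)-\alpha(x_2)_+^2|\leq Ce|x|^3\ \hbox{ in }\ B_{1/2},\with|\alpha|\leq Ce.$$
Take $C_0:=2C$ and $a_k':=a_k+\alpha.$ By Lemma \ref{l:geo}(i), $n(0,\theta)$ tends to
$(0,1),$ so that $\limsup\,[\psi_k-a'_kq_\theta]_\theta\leq C\theta e.$ As
$|a|+e+F=1,$ we have
$$Ce<C_0e+\eta|a|+F\andf C\theta e<C_0\theta e+\eta|a|+F.$$
So both inequalities of the lemma hold for large $k,$ a contradiction.
\end{proof}

We now fix $\theta$ such that $C_0\theta\leq\sqrt\theta/4.$ Next, we choose
$\kappa>0,$ small compared with $\theta^2,$ such that
\begin{equation}\label{eq:kappa}
C_0\kappa\leq\sqrt\theta/4\andf
\theta^\eps<1-2C_0\kappa<1+2C_0\kappa<\theta^{-\eps}.
\end{equation}
Finally, we apply Lemma \ref{l:step} with $\eta:=\kappa/4,$ and assume that
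$\delta\leq\theta/8.$

Let $(\psi,f)$ be a solution in $B_\ell(z).$ Iterating the lemma from $a_0=0$ gives
numbers $a_j$ and $e_j$ at the scales $\theta^j\ell,$ and $N_j:=|a_j|+2C_0e_j$
satisfies $N_{j+1}\leq(1+3C_0\eta)N_j+CF_\ell.$ By \eqref{eq:kappa}, this implies
\begin{equation}\label{eq:growth}
[\psi]_r\leq C(\ell/r)^\eps\bigl([\psi]_\ell+F_\ell\bigr)
\quad\hbox{for all }\ 0<r\leq\ell.
\end{equation}

\subsection{The boundary Harnack principle}

\begin{proposition}\label{p:ref}
Let $z_0\in\d\Omega$ and $\cU:=\Omega\cap B_2(z_0).$ There is a smooth function
$\Psi>0$ on $\cU,$ tending to $0$ at $\d\Omega,$ such that $b:=\nabla^\perp\Psi$ and
$a:=\Psi/d^2$ have the following properties.
\begin{itemize}
\item[(a)] We have $|b|\simeq ad$ and $|Db|\leq Ca$ in $\cU.$ If $x,x'\in\cU$ and
$\max(d(x),d(x'),|x-x'|)\leq\ell\leq2,$ then
\begin{equation}\label{eq:slow}
a(x)\leq C\,a(x')\biggl(\frac{\ell^2}{d(x)d(x')}\biggr)^\eps.
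\end{equation}
\item[(b)] Let $v\in V$ satisfy \eqref{eq:stokes} with $f\in L^2\cap L^4.$ Let
$\ell\leq1$ and $k:=\ell^{-1}\|\nabla v\|+\ell^{1/2}\|f\|_4.$ Then
\begin{equation}\label{eq:Dv}
|Dv|\leq Ck\,\omega_\ell^{-\eps}\quad\hbox{in }\ \Omega,
\end{equation}
and for each $x\in\cU$ there is a real number $c$ such that, at the point $x,$
\begin{equation}\label{eq:harnack}
d^{-1}|v-cb|+|Dv-cDb|\leq Ck\,\omega_\ell^{1/2}.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Construction of $\Psi.$} Let $B:=B_{20}(z_0)$ and $n:=n(z_0,20).$ The function
$\wt q:=((x-z_0)\cdot n-20\delta)_+^2$ vanishes on $B\setminus\Omega.$ Set
$\Psi:=\wt q+\phi,$ where $\phi\in H^2_0(\Omega\cap B)$ is chosen so that $(\Psi,0)$ is
a solution in $B.$ We have $\int\Delta\phi=0,$ and $\Delta\wt q=2$ on $\Omega\cap B$
outside a set of measure at most $C\delta.$ Therefore
$$\|\Delta\phi\|^2=\int(2-\Delta\wt q)\Delta\phi\,dx\leq C\sqrt\delta\,\|\Delta\phi\|,$$
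whence $\|\phi\|_\infty\leq C\sqrt\delta.$

Let $z\in\d\Omega\cap B_4(z_0)$ and $r_j:=10\,\theta^j.$ By Lemma \ref{l:geo}(i), we
have $[\Psi-q_{r_0}]_{r_0}\leq C\sqrt\delta\leq\kappa$ for small $\delta$ (in this
proof, $r_0$ denotes $10$). We claim that there are $a_j>0,$ with $a_0=1,$ such that
\begin{equation}\label{eq:cone}
[\Psi-a_jq_{r_j}]_{r_j}\leq\kappa a_j\andf
\theta^\eps\leq a_{j+1}/a_j\leq\theta^{-\eps}.
\end{equation}
Indeed, if the first inequality holds at rank $j,$ then Lemma \ref{l:step} provides
$a_{j+1}$ with $|a_{j+1}-a_j|\leq2C_0\kappa a_j\leq a_j/2,$ and the new error is at most
$(C_0\theta\kappa+\eta)a_j\leq\kappa a_j/2\leq\kappa a_{j+1}.$
\smallbreak
\emph{Proof of (a).} Let $x\in\cU,$ let $z$ be a nearest boundary point, and choose $j$
such that $r_{j+1}<2d\leq r_j,$ where $d=d(x).$ Since
$B_d(x)\subset\Omega\cap B_{r_j}(z),$ we have
$(x-z)\cdot n(z,r_j)\geq d-\delta r_j\geq3d/4.$ So $\Psi-a_jq_{r_j}$ is biharmonic in
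$B_{d/2}(x),$ and bounded there by $4\kappa\theta^{-2}a_jd^2.$ As $\kappa\theta^{-2}$
is small, \eqref{eq:int1} and \eqref{eq:int2} yield
$$\Psi(x)\simeq a_jd^2,\qquad|b(x)|\simeq a_jd\andf|Db(x)|\leq Ca_j.$$
In particular $a(x)\simeq a_j\simeq[\Psi]_{r_j}.$ Let $[\,\cdot\,]'$ be the seminorm
centered at a boundary point $z'$ nearest to $x'.$ By \eqref{eq:cone}, and because
$B_\ell(z)\subset B_{4\ell}(z'),$
$$a(x)\leq C(\ell/d(x))^\eps[\Psi]_\ell,\qquad[\Psi]_\ell\leq16[\Psi]'_{4\ell}
\andf[\Psi]'_{4\ell}\leq C(\ell/d(x'))^\eps a(x').$$
This gives \eqref{eq:slow}.
\smallbreak
\emph{Proof of (b).} If $d\leq\ell/2,$ then \eqref{eq:start}, \eqref{eq:growth} and the
interior estimates give $|v|/d+|Dv|\leq Ck\omega_\ell^{-\eps}.$ If $d\geq\ell/2,$ then
\eqref{eq:int2} gives $|Dv|\leq Ck.$ This proves \eqref{eq:Dv}. Integrating from the
nearest boundary point, we see that $|v|\leq Ckd\,\omega_\ell^{-\eps}$ everywhere.
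Hence \eqref{eq:harnack} holds with $c=0$ if $2d\geq\theta\ell.$

Assume now that $2d(x)<\theta\ell,$ and let $z$ and $j$ be as in the proof of (a). Let
$i_0\leq j$ be the first index with $r_{i_0}\leq\ell.$ We construct numbers $c_i$ for
$i\geq i_0,$ starting from $c_{i_0}=0,$ and set $E_i:=[\psi-c_i\Psi]_{r_i}.$ Applying
Lemma \ref{l:step} to $\psi-c_i\Psi$ with $a=0$ gives some $a'$ such that
$$|a'|\leq C_0E_i+C_1F_{r_i}\andf
[\psi-c_i\Psi-a'q_{r_{i+1}}]_{r_{i+1}}\leq C_0\theta E_i+C_1F_{r_i}.$$
Let $c_{i+1}:=c_i+a'/a_{i+1}.$ From \eqref{eq:cone} and \eqref{eq:kappa}, we get
$$E_{i+1}\leq C_0\theta E_i+C_1F_{r_i}+\kappa|a'|
\leq\tfrac12\sqrt\theta\,E_i+C\sqrt{r_i}\,\|f\|_4.$$
Since $E_{i_0}\leq Ck,$ it follows that $E_j\leq Ck(r_j/\ell)^{1/2}.$ It remains to
apply \eqref{eq:int1} and \eqref{eq:int2} to $\psi-c_j\Psi$ in $B_{d/2}(x).$
\end{proof}

\subsection{A substitute for $H^2$ regularity}

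For $v\in D(A)$ and $\ell\leq1,$ we set
$$K_v:=\ell^{-1}\|\nabla v\|+\|Av\|\andf M_v:=\ell^{-1}\|v\|+\ell K_v.$$
\begin{proposition}\label{p:glob}
If $u,v\in D(A),$ then $u\cdot\nabla v\in H^1_0(\Omega),$ and
\begin{equation}\label{eq:glob}
\|u\|_\infty\leq CM_u,\qquad\|\nabla v\|_4\leq C\ell^{1/2}K_v,\qquad
\|\nabla(u\cdot\nabla v)\|\leq CM_uK_v.
\end{equation}
In particular, taking $\ell=\min(1,\|\nabla v\|/\|Av\|),$
\begin{equation}\label{eq:L4}
\|\nabla v\|_4\leq C\bigl(\|\nabla v\|^{1/2}\|Av\|^{1/2}+\|\nabla v\|\bigr).
\end{equation}
\end{proposition}
\begin{proof}
For $x\in\Omega,$ let $\varrho(x):=\ell\,\omega_\ell(x)/4,$ $W_x:=B_{\varrho(x)}(x)$ and
$$G(x):=\ell^{-1}\|\nabla v\|_{L^2(B_{2\ell}(x))}+\|Av\|_{L^2(B_{2\ell}(x))}\leq K_v.$$
We use \eqref{eq:start}, \eqref{eq:growth} and \eqref{eq:int1} if $d(x)\leq\ell/2,$ and
\eqref{eq:int1} alone otherwise. In both cases,
$$\|u\|_{L^\infty(W_x)}\leq CM_u\,\omega_\ell(x)^{1-\eps},\qquad
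\varrho^{-\frac12}\|\nabla v\|_{L^4(W_x)}+\|\nabla^2v\|_{L^2(W_x)}
\leq CG(x)\,\omega_\ell(x)^{-\eps}.$$
This gives the first inequality. As $\varrho$ is $1/4$-Lipschitz, any $g\geq0$
satisfies $\int_\Omega g\leq C\int_\Omega\varrho(x)^{-2}(\int_{W_x}g)\,dx.$ Besides,
Fubini's theorem and Lemma \ref{l:geo}(iii) yield
$\int_\Omega G^2\omega_\ell^{-1/2}\leq C\ell^2K_v^2.$ Therefore
$$\begin{aligned}
\|\nabla v\|_4^4&\leq C\int_\Omega G^4\omega_\ell^{-4\eps}\,dx\leq C\ell^2K_v^4,\\
\bigl\||u|\,|\nabla^2v|\bigr\|^2&\leq C\ell^{-2}M_u^2\int_\Omega G^2\omega_\ell^{-4\eps}\,dx
\leq CM_u^2K_v^2.
\end{aligned}$$
Since also $\|\nabla u\|_4\|\nabla v\|_4\leq CM_uK_v,$ we get \eqref{eq:glob}. Finally,
Hardy's inequality in $L^4$ shows that $(u\cdot\nabla v)/\omega_1$ is in $L^2,$ so that
$u\cdot\nabla v\in H^1_0(\Omega).$
\end{proof}

\section{Weak solutions and time weighted estimates}\label{s:weak}

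Let $\bar u\in E_T.$ A bounded solution of $\rho_t+\div(\rho\bar u)=0$ in $\Omega,$
extended by $\rho_*,$ solves the same equation in $\R^2.$ To see this, cut off the test
functions at distance $h$ from $\d\Omega$ and use Hardy's inequality to let $h\to0.$
The theory of R.J. DiPerna and P.-L. Lions \cite{DL} thus applies: for a divergence
free field in $L^2(0,T;H^1(\R^2))$ and a bounded datum, there is a unique bounded
solution, it belongs to $C([0,T];L^1_{loc}),$ and it keeps the bounds \eqref{eq:rho0}.

\subsection{The linearized momentum equation}

For such a pair $(\rho,\bar u),$ we consider
\begin{equation}\label{eq:lin}
(\rho v)_t+\div(\rho\bar u\otimes v)-\Delta v+\nabla P=f,\qquad\div v=0,
\qquad v|_{t=0}=v_0.
\end{equation}
\begin{proposition}\label{p:lin}
For $v_0\in H$ and $f\in L^2(0,T;L^2),$ System \eqref{eq:lin} has a unique weak
solution $v\in E_T.$ It satisfies
\begin{equation}\label{eq:H1}
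\sup_{t\leq T}\,t\|\nabla v\|^2+\int_0^Tt\bigl(\|v_t\|^2+\|Av\|^2\bigr)dt
\leq C\bigl(\|v_0\|^2+\|f\|_{L^2(0,T;L^2)}^2\bigr),
\end{equation}
where $C$ depends only on $T,$ $\rho_*,$ $\rho^*$ and $\|\bar u\|_{E_T}.$ If
$v_0\in V,$ then the left-hand side is finite without the weight $t.$ If $f=0,$ then
$v$ satisfies \eqref{eq:energy} with the sign $\leq.$
\end{proposition}
\begin{proof}
Let $\Pi_n$ be the orthogonal projector of $L^2$ onto the spectral subspace $H_n$ of
$A$ that corresponds to $[0,n].$ We solve
\begin{equation}\label{eq:gal}
\Pi_n\bigl(\rho(v_t+\bar u\cdot\nabla v)\bigr)+Av=\Pi_nf,\qquad v(0)=\Pi_nv_0.
\end{equation}
The operator $\Pi_n\rho$ is uniformly invertible on $H_n,$ and \eqref{eq:L4} gives
$\|\bar u\cdot\nabla v\|\leq C_n\|\bar u\|_4\|v\|.$ So \eqref{eq:gal} is a linear
differential equation in $H_n,$ with a solution in $H^1(0,T;H_n).$ Testing with $v$
and using the mass equation, we get
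$$\frac12\frac d{dt}\|\sqrt\rho\,v\|^2+\|\nabla v\|^2=\int f\cdot v\,dx.$$
Next, \eqref{eq:gal}, \eqref{eq:L4} and Young's inequality imply that
\begin{equation}\label{eq:Av}
\|Av\|\leq C\bigl(\|v_t\|+(1+\|\bar u\|_4^2)\|\nabla v\|+\|f\|\bigr).
\end{equation}
Testing \eqref{eq:gal} with $v_t$ and using \eqref{eq:L4} again thus gives, for some
$c>0,$
$$\frac d{dt}\|\nabla v\|^2+c\bigl(\|v_t\|^2+\|Av\|^2\bigr)
\leq C(1+\|\bar u\|_4^4)\|\nabla v\|^2+C\|f\|^2.$$
By \eqref{eq:lad}, $\|\bar u\|_4^4$ is integrable. Gronwall's lemma, with or without the
weight $t,$ gives the announced bounds uniformly in $n,$ and a weak limit provides a
solution.

Let $e\in E_T$ be a weak solution with zero data. Reversing time in the existence
part, we find $\phi\in H^1(0,T;H)\cap L^2(0,T;V)$ such that $\phi(T)=0$ and, for
almost every $t,$
$$\int\bigl(\rho(\phi_t+\bar u\cdot\nabla\phi)\cdot\varphi
-\nabla\phi:\nabla\varphi\bigr)dx=\int e\cdot\varphi\,dx
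\quad\hbox{for all }\ \varphi\in V.$$
Since $\rho\bar u\otimes e\in L^2(0,T;L^2),$ the field $\phi$ is by density an
admissible test function for $e.$ Taking $\varphi=e(t)$ gives
$\int_0^T\|e\|^2\,dt=0.$
\end{proof}

\subsection{Existence}

We construct $(\rho^n,u^n)$ on successive intervals of length $1/n,$ by solving the
mass equation and \eqref{eq:lin} with data $(\rho_0,u_0),$ $f=0$ and drift
$\bar u^n(t):=u^n(t-1/n),$ where $\bar u^n:=0$ for $t<1/n.$ The energy inequality
bounds $u^n$ and $\bar u^n$ in $E_T.$ Hence \eqref{eq:H1} holds uniformly. Along a
subsequence, $u^n$ and $\bar u^n$ converge to the same limit $u$ in
$L^2_{loc}([0,\infty)\times\R^2),$ and $\rho^n$ converges weakly $*$ in $L^\infty.$
The limit is a weak solution of (INS).

\subsection{Regularity of an arbitrary weak solution}

Let $(\rho,u)$ be any weak solution. Then $u$ solves \eqref{eq:lin} with $\bar u=u$ and
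$f=0.$ By uniqueness, it is the weak limit of the solutions of \eqref{eq:gal}, and it
satisfies \eqref{eq:H1} and the energy inequality. In particular $u$ is continuous in
$H$ for $t>0.$ When $t\to0,$ the weak formulation gives
$\int\rho u\cdot u_0\to\int\rho_0|u_0|^2,$ and we also have
$\int\rho|u_0|^2\to\int\rho_0|u_0|^2.$ Expanding $\int\rho|u-u_0|^2,$ we deduce that
$u(t)\to u_0$ in $L^2.$ The energy balance holds between positive times by
\eqref{eq:H1}, hence from $t=0.$
\smallbreak
Let us prove \eqref{eq:decay} for $T=1.$ The general case follows by shifting the
origin of time. Constants may now depend on $u.$ We use Proposition \ref{p:glob} with
$\ell=\sqrt t.$ By \eqref{eq:H1} and \eqref{eq:lad},
$$m(t):=t\|u_t\|^2+t\|Au\|^2\ \hbox{ is in }\ L^1(0,1),\qquad
M_u^2\leq C(t^{-1}+m)\andf\|u\|_4\leq Ct^{-1/4}.$$
Let $v$ be the solution of \eqref{eq:gal} and $g:=u\cdot\nabla v.$ From
\eqref{eq:glob} and \eqref{eq:Av}, we get
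\begin{equation}\label{eq:g}
\|g\|\leq CK_v,\qquad\|\nabla g\|\leq CM_uK_v\andf
K_v\leq C\bigl(\|v_t\|+t^{-1/2}\|\nabla v\|\bigr).
\end{equation}
Because $\rho_t=-\div(\rho u),$ the bounds \eqref{eq:glob} show that the coefficients
of \eqref{eq:gal}, seen as operators on $H_n,$ are absolutely continuous for $t>0.$ We
may therefore differentiate \eqref{eq:gal} and test with $v_t$:
$$\frac12\frac d{dt}\|\sqrt\rho\,v_t\|^2+\|\nabla v_t\|^2
=-\int\rho u\cdot\nabla\bigl(|v_t|^2+g\cdot v_t\bigr)dx
-\int\rho(u_t\cdot\nabla v)\cdot v_t\,dx.$$
The right-hand side is at most
$$CM_u(\|v_t\|+K_v)\|\nabla v_t\|+CM_u^2K_v\|v_t\|
+Ct^{1/4}\|u_t\|\,K_v\|v_t\|^{1/2}\|\nabla v_t\|^{1/2}.$$
As $(t^{1/4}\|u_t\|)^{4/3}\leq t^{-1}+m,$ Young's inequality and \eqref{eq:g} lead to
$$\frac d{dt}\bigl(t^2\|\sqrt\rho\,v_t\|^2\bigr)+t^2\|\nabla v_t\|^2
\leq Cm\,t^2\|v_t\|^2+C\bigl(t\|v_t\|^2+\|\nabla v\|^2+m\,t\|\nabla v\|^2\bigr).$$
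By \eqref{eq:H1}, the last group of terms is bounded in $L^1(0,1)$ uniformly in $n,$
and $t\|v_t\|$ tends to $0$ along a sequence of times going to $0.$ Applying
Gronwall's lemma, then letting $n\to\infty,$ we obtain
$$\sup_{t\leq1}\,t\bigl(\|u_t\|+K_u\bigr)+\int_0^1t^2\|\nabla u_t\|^2\,dt<\infty.$$
Consequently $\|u\|_\infty\leq CM_u\leq Ct^{-1/2},$ and
$$\|u\cdot\nabla u\|+\sqrt t\,\|\nabla(u\cdot\nabla u)\|\leq CK_u.$$
Since $tK_u^2$ is integrable, \eqref{eq:decay} follows. Note also that
$\dot u(t)\in H^1_0(\Omega)$ for almost every~$t.$

\section{Estimates for the flow}\label{s:flow}

We now prove Theorem \ref{thm:2}. For almost every $t\leq1,$ the field $u(t)$ satisfies
\eqref{eq:stokes} with $f=-\rho\dot u.$ So Proposition \ref{p:ref}(b) applies with
$$\ell=\sqrt t\andf k(t):=t^{-1/2}\|\nabla u\|+t^{1/4}\|\rho\dot u\|_4.$$
By \eqref{eq:lad} and \eqref{eq:decay}, the function $tk^2$ is integrable on $(0,1).$
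Below, the constants $C$ may depend on the quantities in \eqref{eq:decay} for $T=1,$
but not on $T_0.$ For $0<s\leq t\leq T_0,$ we have
$$\int_s^tk\,d\tau\leq\biggl(\int_0^{T_0}\tau k^2\,d\tau\biggr)^{1/2}\sqrt{\log(t/s)}.$$
Hence we may choose $T_0\leq1$ so small that
\begin{equation}\label{eq:T0}
\int_0^{T_0}\|u\|_\infty\,dt\leq\frac12\andf
\exp\biggl(C\int_s^tk\,d\tau\biggr)\leq2\Bigl(\frac ts\Bigr)^\eps
\end{equation}
for each of the finitely many constants $C$ that occur in such an exponential below.

\subsection{An approximate first integral}

By \eqref{eq:int2}, $u$ belongs to $L^1_{loc}((0,T_0];C^{1,1/2}_{loc}(\Omega)),$ so it
has a local $C^1$ flow. Let $X(t)$ be a trajectory that lies in one of the sets $\cU$ of
Proposition \ref{p:ref}. As $b\cdot\nabla\Psi=0,$ Inequality \eqref{eq:harnack} gives
\begin{equation}\label{eq:Psi}
\Bigl|\frac d{dt}\Psi(X)\Bigr|=|(u-cb)\cdot\nabla\Psi|\leq Ck\,d\,|b|\leq Ck\,\Psi(X).
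\end{equation}
Thus no trajectory meets $\d\Omega$ at a positive time, either forward or backward.
Since $u$ is bounded for positive times and divergence free, $X(t;s,\cdot)$ is a measure
preserving $C^1$ diffeomorphism of $\Omega.$

\subsection{Particles that start in the boundary layer}

Assume that $d_0:=d(x)\leq\sqrt s,$ and write $X(t):=X(t;s,x).$ Take for $z_0$ a
boundary point nearest to $x.$ By \eqref{eq:T0}, the trajectory remains in $\cU.$ We
shall measure all quantities in powers of
$$Z(t):=\sqrt t/d_0\geq1,\quad\hbox{noting that }\ t/s\leq Z(t)^2.$$
Let $\lambda:=d(X(t))/d_0$ and $\mu:=a(X(t))/a(x).$ As $\Psi=ad^2,$ we get from
\eqref{eq:Psi} and \eqref{eq:T0} that
$$|\log(\mu\lambda^2)|\leq C+2\eps\log Z.$$
Next, \eqref{eq:decay} implies that $|X(t)-x|+d(X(t))\leq C\sqrt t.$ So \eqref{eq:slow}
gives
$$|\log\mu|\leq C+2\eps\log Z+\eps|\log\lambda|.$$
It follows that $|\log\lambda|$ and $|\log\mu|$ are both at most $C+3\eps\log Z.$
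Let us set $\beta(t):=b(X(t)),$ $\beta_0:=|b(x)|$ and
$\omega(t):=\omega_{\sqrt t}(X(t))=\min(1,\lambda/Z).$ Then
\begin{equation}\label{eq:powers}
C^{-1}Z^{-6\eps}\leq|\beta|/\beta_0\leq CZ^{6\eps},\qquad
\omega^{1/2}\leq CZ^{-1/3}\andf\omega^{-\eps}\leq CZ^{2\eps}.
\end{equation}

Now comes the main point: $\beta$ almost solves the linearized flow equation. Indeed,
for any real number $c,$
$$\beta'=Du\,\beta+R\with R:=Db\,u-Du\,b=Db\,(u-cb)-(Du-cDb)\,b.$$
Choosing $c$ as in \eqref{eq:harnack} and using $d\,|Db|\leq C|b|,$ we find that
\begin{equation}\label{eq:R}
|R|\leq Ck\,\omega^{1/2}|\beta|.
\end{equation}
Let $\xi$ be a solution of $\xi'=Du(t,X(t))\,\xi.$ We decompose it as
$$\xi=\xi_1\beta+\zeta\with\zeta:=\xi_2\,\beta^\perp/|\beta|^2\andf
\xi_2:=\det(\beta,\xi).$$
As $Du$ is trace free, differentiating $\xi_2$ and $\xi_1=\xi\cdot\beta/|\beta|^2$ gives
$$\xi_2'=\det(R,\xi)\andf
|\beta|^2\xi_1'=-\xi_1\,R\cdot\beta+(Du\,\zeta)\cdot\beta+\zeta\cdot\beta'.$$
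Hence, by \eqref{eq:R}, \eqref{eq:Dv} and \eqref{eq:powers},
$$\begin{aligned}
|\xi_1'|&\leq Ck\bigl(|\xi_1|+\omega^{-\eps}|\beta|^{-2}|\xi_2|\bigr)
\leq Ck\bigl(|\xi_1|+Z^{14\eps}\beta_0^{-2}|\xi_2|\bigr),\\
|\xi_2'|&\leq Ck\,\omega^{1/2}\bigl(|\beta|^2|\xi_1|+|\xi_2|\bigr)
\leq Ck\bigl(Z^{12\eps-\frac13}\beta_0^2|\xi_1|+|\xi_2|\bigr).
\end{aligned}$$
Since $26\eps\leq1/3$ and $Z'/Z=1/(2t),$ the quantity
$\mathcal N:=|\xi_1|+Z^{14\eps}\beta_0^{-2}|\xi_2|$ satisfies
$$\mathcal N'\leq\bigl(Ck+7\eps/t\bigr)\mathcal N.$$
By \eqref{eq:T0}, this yields $\mathcal N(t)\leq2(Z(t)/Z(s))^{16\eps}\mathcal N(s).$
On the other hand,
$$\mathcal N(s)\leq2Z(s)^{14\eps}|\xi(s)|/\beta_0\andf
|\xi(t)|\leq C\beta_0Z(t)^{6\eps}\mathcal N(t).$$
Remembering that $22\eps=\gamma,$ we conclude that
\begin{equation}\label{eq:layer}
|DX(t;s,x)|\leq C\bigl(\sqrt t/d(x)\bigr)^{\gamma}\quad\hbox{if }\ d(x)\leq\sqrt s.
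\end{equation}

\subsection{End of the proof of Theorem \ref{thm:2}}

Assume that $d(x)>\sqrt s.$ Let $s'$ be the first time in $[s,t]$ at which
$d(X(s'))=\sqrt{s'},$ with $s':=t$ if there is none. On $[s,s'],$ Inequality
\eqref{eq:Dv} gives $|Du|\leq Ck$ along the trajectory, whence
$|DX(s';s,x)|\leq2(s'/s)^\eps.$ If $s'<t,$ then \eqref{eq:layer} bounds the derivative
of the flow from $s'$ to $t$ by $C(t/s')^{\gamma/2}.$ The product is at most
$C(t/s)^{\gamma/2},$ which completes the proof of \eqref{eq:DX}.

To prove \eqref{eq:holder}, let $h:=|x-y|$ and $s':=\min(t,\max(s,h^2)).$ Since
$\|u(\tau)\|_\infty\leq C\tau^{-1/2},$ the two particles are within distance $Ch$ at
time $s'.$ If $s'<t,$ then $s'\geq h^2,$ so that
$|DX(t;s',\cdot)|\leq C\min(h,d)^{-\gamma}.$ Integrating this bound along the path of
Lemma \ref{l:geo}(v) gives the result.\qed

\section{Uniqueness and stability}\label{s:uniq}

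Let $(\rho,u)$ and $(\wt\rho,\wt u)$ be two weak solutions with the same initial
density. Both have the regularity established in Section \ref{s:weak}. We apply
Theorem \ref{thm:2} to $u,$ with $\gamma=1/5,$ and fix $T\leq T_0.$ Set
$$w:=\wt u-u,\qquad\sigma:=\wt\rho-\rho\andf
Y:=\|w\|_{L^\infty(0,T;L^2)}+\|\nabla w\|_{L^2(0,T;L^2)}.$$
We have $\sigma_t+\div(\sigma u)=-\div(\wt\rho w)$ and, in duality with $V,$
$$\wt\rho(w_t+\wt u\cdot\nabla w)-\Delta w=-\wt\rho\,w\cdot\nabla u-\sigma\dot u.$$
We test this equation with $w$ on $[s,t],$ then let $s\to0,$ using the continuity of
$w$ in $L^2.$ Thanks to \eqref{eq:lad}, we get
\begin{equation}\label{eq:Y}
Y^2\leq C\|w(0)\|^2+C\|\nabla u\|_{L^2(0,T;L^2)}Y^2
+C\int_0^T\biggl|\int\sigma\,\dot u\cdot w\,dx\biggr|\,dt.
\end{equation}

\subsection{The difference of the densities}

Fix $t\leq T$ and $F\in C_c^\infty(\Omega).$ The function $\Phi(s,x):=F(X(t;s,x))$
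satisfies $\Phi_s+u\cdot\nabla\Phi=0.$ For any $s_0>0,$ it is Lipschitz with compact
support in $[s_0,t]\times\Omega.$ Therefore
$$\int\sigma(t)F\,dx=\int\sigma(s_0)\Phi(s_0)\,dx
+\int_{s_0}^t\!\int\wt\rho\,w\cdot\nabla\Phi\,dx\,ds.$$
The first term of the right-hand side tends to $0$ with $s_0.$ Indeed $\Phi$ is
bounded, its support stays in a bounded set, and $\sigma(s_0)\to0$ in $L^1_{loc}.$

Since $\gamma\leq1/4,$ Inequality \eqref{eq:DX} implies that
$|DX(t;s,\cdot)|\leq C(t/s)^{1/8}\omega_{\sqrt s}^{-1/4}.$ As the flow preserves the
measure, H\"older's inequality gives
\begin{equation}\label{eq:sigma}
\biggl|\int\sigma(t)F\,dx\biggr|\leq Ct\,h(t)\|\nabla F\|_{4/3}\with
h(t):=\frac1t\int_0^t\Bigl(\frac ts\Bigr)^{\frac18}
\bigl\|\omega_{\sqrt s}^{-1/4}w(s)\bigr\|_4\,ds.
\end{equation}
We claim that
\begin{equation}\label{eq:h}
\|h\|_{L^4(0,T)}\leq CY.
\end{equation}
By Hardy's inequality, \eqref{eq:lad} and $\|w\|_6^3\leq C\|w\|\|\nabla w\|^2,$ we have
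$$\bigl\|\omega_{\sqrt s}^{-1/4}w\bigr\|_4^4
\leq\|w\|_4^4+\sqrt s\int_{\{d<1\}}\frac{|w|}d\,|w|^3\,dx
\leq C\bigl(\|w\|^2\|\nabla w\|^2+\sqrt s\,\|w\|\|\nabla w\|^3\bigr).$$
Let $y(s):=\sqrt s\,\|\nabla w(s)\|,$ so that $\|y\|_{L^2((0,T),ds/s)}\leq Y.$ Then
$$t^{1/4}h(t)\leq C\int_0^t\Bigl(\frac st\Bigr)^{\frac58}
\bigl(Y^{\frac12}y(s)^{\frac12}+Y^{\frac14}y(s)^{\frac34}\bigr)\frac{ds}s\cdotp$$
This is a convolution on the multiplicative group $(0,\infty),$ and its kernel belongs
to all the spaces $L^q(ds/s).$ The two terms in parentheses have norm at most $Y$ in
$L^4(ds/s)$ and $L^{8/3}(ds/s),$ respectively. By Young's inequality, the norm of
$t^{1/4}h$ in $L^4(dt/t)$ is at most $CY,$ which is \eqref{eq:h}.

\subsection{End of the proof of Theorem \ref{thm:1}}

For almost every $t,$ both $\dot u$ and $w$ are in $H^1_0(\Omega).$ By density, we may
thus take $F=\dot u\cdot w$ in \eqref{eq:sigma}, and
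$$\|\nabla F\|_{4/3}\leq\|\nabla\dot u\|\,\|w\|_4+\|\dot u\|_4\|\nabla w\|.$$
Owing to \eqref{eq:h} and \eqref{eq:lad}, the last term of \eqref{eq:Y} is bounded by
$$C\bigl(\|t\nabla\dot u\|_{L^2(0,T;L^2)}+\|t\dot u\|_{L^4(0,T;L^4)}\bigr)Y^2.$$
By \eqref{eq:decay} and \eqref{eq:lad}, these two norms tend to $0$ with $T.$ So, for
some $T>0$ depending only on $(\rho,u),$ Inequality \eqref{eq:Y} becomes
$Y\leq C\|w(0)\|.$ This is \eqref{eq:stab}.

If the data coincide, then $w=0$ on $[0,T],$ and $\sigma=0$ there by \eqref{eq:sigma}.
Suppose that the largest time $t_1$ up to which the two solutions agree is finite.
They agree at $t_1$ by continuity, and they are weak solutions on $[t_1,\infty).$
Applying the above argument from $t_1$ gives a contradiction. Existence and the other
assertions were proved in Section \ref{s:weak}.\qed

\section{Appendix}

The following properties of flat domains are standard. We indicate their proofs for
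completeness.
\begin{lemma}\label{l:geo}
Let $\Omega$ be $(\delta,10^3)$-flat, with $\delta$ less than a small absolute constant.
\begin{itemize}
\item[(i)] If $z,z'\in\d\Omega,$ $r\leq10^3$ and $B_{\theta r}(z')\subset B_r(z),$ then
$|n(z,r)-n(z',\theta r)|\leq C\delta/\theta.$
\item[(ii)] If $1<p<\infty$ and $v\in W^{1,p}(\R^2)$ vanishes outside $\Omega,$ then
$\|v/d\|_{L^p(\{0<d<1\})}\leq C_p\|\nabla v\|_p$ (Hardy's inequality). A compactly
supported $\phi\in H^2(\R^2)$ that vanishes outside $\Omega$ belongs to
$H^2_0(\Omega).$
\item[(iii)] For $y\in\R^2$ and $\ell\leq1,$ we have
$\int_{\Omega\cap B_{2\ell}(y)}\omega_\ell^{-1/2}\,dx\leq C\ell^2.$
\item[(iv)] If $v\in V$ and $z\in\d\Omega,$ then $v=\nabla^\perp\psi$ for some
$\psi\in H^2_{loc}(\R^2)$ that vanishes on $B_{50}(z)\setminus\Omega.$
\item[(v)] Two points of $\Omega$ at distance at most $h\leq1$ are joined by a path in
$\Omega$ along which the integral of $\min(h,d)^{-\gamma}$ is at most $Ch^{1-\gamma}.$
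\end{itemize}
\end{lemma}
\begin{proof}
(i) Write $n=n(z,r)$ and $n'=n(z',\theta r).$ We have $|(z'-z)\cdot n|\leq\delta r.$
Hence $(x-z')\cdot n>-2\delta r$ for all $x\in B_{\theta r}(z')$ such that
$(x-z')\cdot n'>\delta\theta r,$ which gives the claim.

(ii) If $d(x)<1,$ then $v$ vanishes on a fixed portion of $B_{2d(x)}(x).$ So
$|v(x)|\leq Cd(x)\mathcal M|\nabla v|(x)$ almost everywhere, where $\mathcal M$ is the
maximal operator restricted to radii at most $Cd(x)$ (see \cite{Haj}). This gives
Hardy's inequality. Using the pointwise bound for $\nabla\phi,$ then for $\phi,$ we see
that $\nabla\phi/d$ and $\phi/d^2$ are in $L^2(\Omega).$ One may therefore cut off
$\phi$ near $\d\Omega.$

(iii) Let $z\in\d\Omega$ and $\delta\leq\vartheta.$ The set $\d\Omega\cap B_r(z)$ lies in
a strip of width $2\delta r,$ so it is covered by $C/\vartheta$ balls of radius
$\vartheta r$ centered on $\d\Omega.$ Fix $\vartheta$ such that
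$C/\vartheta\leq\vartheta^{-5/4}$ and iterate. This shows that
$\{0<d<\tau\ell\}\cap B_{2\ell}(y)$ has measure at most $C\tau^{3/4}\ell^2$ for
$\tau\leq1,$ whence the result.

(iv) A stream function $\psi$ of $v$ is continuous, and it is constant on each exterior
ball $E(z,r):=B_{r/4}(z-\frac r2n(z,r)).$ By (i), $E(z,r)$ meets $E(z,0.9\,r).$ Hence
$\psi=\psi(z)$ on $E(z,10^3).$ Again by (i), $E(z,10^3)$ meets $E(z',10^3)$ if
$|z-z'|\leq100,$ so that $\psi$ is constant on $\d\Omega\cap B_{100}(z).$ Finally, at
any exterior point, $\psi$ takes the same value as at the nearest boundary point.

(v) If one of the points has $d\geq2h,$ take the segment. Otherwise, let $z$ be a
boundary point nearest to the first point $x.$ Follow the polygonal line from $x$
through the points $z+\frac r2n(z,r),$ where $r$ increases from $2d(x)$ to $100h$ by
factors between $1.01$ and $1.1.$ By (i), $d\simeq r$ on the corresponding segments.
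Do the same for the second point, and join the two endpoints by a segment, on which
$d\geq h.$
\end{proof}

\end{document}
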